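\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Br}{\mathcal B_{\mathrm{rect}}}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Kc}{\mathcal K}
\newcommand{\nn}{\mathbf n}
\newcommand{\bt}{\mathbf t}
\newcommand{\rf}{\mathsf r}
\newcommand{\p}{\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Quantum limits in partially rectangular billiards]
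{Quantum limits in generic partially rectangular billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In a generic partially rectangular billiard, taken in a class of Lipschitz
domains, the bouncing ball orbits are the only obstruction to
equidistribution. Every semiclassical measure is a convex combination of the
Liouville measure and of a measure carried by these orbits, and every
proportion is attained by a sequence of eigenfunctions. The classification
also holds for quasimodes of width $o(\sqrt E)$ and for billiard trajectories.
When there is no rectangle, the method gives uniquely ergodic planar billiards.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the high energy limits of eigenfunctions in billiards that
contain a rectangle, the model being the Bunimovich stadium. If the billiard
flow is ergodic, the quantum ergodicity theorem (\cite{GL,ZZ} in this setting)
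provides a subsequence of density one that equidistributes in phase space. It
gives no information on the other eigenfunctions. Two kinds of exceptions have
been seen numerically: bouncing ball modes, which live on the vertical orbits
of the rectangle (see \cite{BSS}), and scars along unstable periodic orbits
\cite{Hel}. A basic question is whether the first kind is the only one that
survives in the limit.

The known results deal with the bouncing ball part. Burq-Zworski \cite{BZ}
showed that eigenfunctions cannot concentrate strictly inside the rectangle.
Burq-Hassell-Wunsch \cite{BHW} bounded the mass in the wings from below by a
power of the energy, and Hillairet-Marzuola \cite{HM} improved the power for
non-resonant energies. In the other direction, Hassell \cite{Has} proved that
almost every stadium has a semiclassical measure charging the bouncing ball
orbits; see \cite{LL,Han} for consequences in physical space. Recently,
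Li-Zworski \cite{LZ} obtained full concentration for almost every stretched
stadium. These results leave open what an exceptional sequence may do away from
the bouncing ball orbits.

We answer the question for generic wings. For billiards close to the stadium
the result reads as follows. We denote by $m_\Omega$ the normalized Liouville
measure on $\Omega\times S^1$.

\begin{thm}\label{thm:intro}
Any Bunimovich stadium can be approximated, in the Lipschitz norm of the
boundary curve, by billiards $\Omega$ with a rectangular part $R$ that have the
following properties.
\begin{enumerate}
\item Every semiclassical measure of Dirichlet eigenfunctions has the form
\begin{equation}\label{eq:form}
(1-\theta)\,m_\Omega+\theta\,\mu_{bb},\qquad 0\le\theta\le1,
\end{equation}
where $\mu_{bb}$ is a probability measure on the vertical unit vectors over
$R$. The same holds for normalized sequences such that
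$\|(\Delta-E)u\|=o(\sqrt E)$.
\item Every $\theta\in[0,1]$ is attained by a sequence of eigenfunctions.
\item Every limit of uniform measures on longer and longer billiard
trajectories has the form \eqref{eq:form}. In particular, the billiard is
ergodic and its only periodic orbits are the bouncing ball orbits.
\end{enumerate}
\end{thm}

Thus, whatever mass an exceptional sequence keeps off the bouncing ball orbits
is spread uniformly, and there is no scarring elsewhere. We will prove that
these properties are generic in the sense of Baire, near any partially
rectangular billiard (Theorem \ref{thm:main}). If the horizontal sides may be
perturbed too, the term $\mu_{bb}$ disappears. We then get uniquely ergodic
billiards, in which all quasimodes of width $o(\sqrt E)$ equidistribute
(Corollary \ref{cor:ue}). They are limits of polygons and have no periodic
orbit, in contrast with the result of Forni \cite{For} for finite polygons. One
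may also compare with \cite{CG}, where equidistribution of all eigenfunctions is
obtained by perturbing the operator rather than the domain.

Our generic wings have a dense countable set of small corners. We prove nothing
about the stadium itself, for which the statement on eigenfunctions in (1)
remains open.

The method is to build polygons in which \emph{all} orbits are nearly
equidistributed, and to show that this property is stable. We cut small notches
with random angles along the sides of a given polygon. As long as an orbit meets
new notches, it behaves like a random billiard in the sense of Feres \cite{Fer}.
Flat mirrors separate nearby orbits only linearly, so that a large deviation
bound controls all such orbits at once. The orbits that keep returning to the
same notches are removed with the Lov\'asz local lemma. Proving generic
properties by polygonal approximation goes back to \cite{ZK,KMS}, and unique
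ergodicity was used to equidistribute all eigenfunctions of some quantum maps in
\cite{MR}. The passage to eigenfunctions needs the boundary equation of
G\'erard-Leichtnam \cite{GL} at corners and under Lipschitz perturbations. We
prove it in an appendix; it reflects the weakness of non-geometric diffraction,
which is known for cones \cite{CT,MW}. Statement (2) combines the arguments of
\cite{Has,LZ} with the non-crossing rule.

\section{The setting}\label{sec:setting}

Let $\mathcal X$ be the closure of the piecewise affine maps
$\gamma:\RR/\ZZ\to\RR^2$ for the norm $\|\gamma\|_\infty+\|\gamma'\|_\infty$.
Its elements have one-sided derivatives everywhere, and these agree outside a
countable set. We consider two classes of billiards.
\begin{itemize}
\item[-] $\Bc$ is the open subset of $\mathcal X$ formed by the positively
oriented bi-Lipschitz embeddings. Each of them bounds a Lipschitz domain
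$\Omega$, and we write $\Omega\in\Bc$.
\item[-] Fix $L>0$ and two disjoint closed arcs of $\RR/\ZZ$. We write
$\Omega\in\Br$ if $\Omega\in\Bc$ and, for some $B>0$, these arcs are mapped
affinely onto the lower and upper sides of
$R=[-B,0]\times[0,L]\subset\overline\Omega$. We require that $\p\Omega$ meets
$R$ only along these sides, and has no vertical one-sided tangent at the corners
of $R$.
\end{itemize}
Both classes are open subsets of complete metric spaces, and polygons are dense
in both. The second one contains the stadia. We set
\[
\Tc=R\times\{(0,\pm1)\}\ \text{ in the class }\Br,\qquad
\Tc=\emptyset\ \text{ in the class }\Bc .
\]
An edge of a polygon is \emph{free} unless we work in $\Br$ and it is a
horizontal side of $R$.

Let $\Delta=-\p_1^2-\p_2^2$. A \emph{quasimode} is a sequence
$u_n\in H^1_0(\Omega)$ such that, for some $h_n\to0$,
\begin{equation}\label{eq:quasi}
\|u_n\|_{L^2}=1,\qquad \|(h_n^2\Delta-1)u_n\|_{L^2(\Omega)}=o(h_n).
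\end{equation}
We extend $u_n$ by zero. Its semiclassical measures on $T^*\RR^2$ (see
\cite{Ger}) are probability measures on $\overline\Omega\times S^1$ by Lemma
\ref{lem:apriori}.

A \emph{trajectory} is a unit speed broken line in $\overline\Omega$ with
finitely many specular reflections, at boundary points that are not corners.
Almost every line meets $\p\Omega$ finitely often and transversally, so the
billiard flow is defined almost everywhere and preserves $m_\Omega$, as usual.

A \emph{limit measure} of $\Omega$ is either a semiclassical measure of a
quasimode, or a weak limit of the uniform probability measures, in phase space,
on trajectories whose lengths go to infinity.

\section{Polygonal approximation}

\subsection{Rays}
Let $Q$ be a polygon. For a closed edge $e$, we denote by $\nn_e$ the inward unit
normal and by $\rf_e$ the linear reflection across the direction of $e$. A
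\emph{ray} is a unit speed broken line in $\overline Q$ whose direction changes
only by reflections $\xi\mapsto\rf_e\xi$. Such a reflection is allowed when the
point is on $e$ and $\xi\cdot\nn_e<0$. At a vertex, several reflections may
follow each other at the same instant, so that a ray may have several
continuations. For $\rho>0$ we define $\rho$-rays in the same way, replacing
$\overline Q$ and $e$ by their open $\rho$-neighbourhoods.

\begin{lem}\label{lem:vertex}
The number of consecutive reflections on two adjacent edges is bounded in terms
of their angle.
\end{lem}

\begin{proof}
The two edges must alternate. The initial direction thus has a negative scalar
product with $\nn_1,\ \rf_1\nn_2,\ \rf_1\rf_2\nn_1,\dots$. These vectors turn by
a constant angle in $(0,\pi)$, so they leave any half-plane after a bounded
number of steps.
\end{proof}

Hence the number of reflections per unit time is bounded, uniformly for small
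$\rho$. Every ray extends to all times, and a reversed ray is a ray.

\subsection{Comparing $\Omega$ and $Q$}
Let $\varphi\in C_c^\infty(\RR^2\times S^1)$ be real and let $\eps>0$. We
consider the following property of $Q$: there is a constant $C$ such that, on
every ray and for every $t\ge0$,
\begin{equation}\label{eq:rays}
\int_0^t\varphi(x(s),\xi(s))\,ds\le\eps t+C .
\end{equation}
The next lemma is the usual construction of a sub-action in ergodic
optimization.

\begin{lem}\label{lem:escape}
If \eqref{eq:rays} holds, there is $a\in C^\infty(\RR^2\times S^1)$ such that
\begin{gather}
\xi\cdot\nabla_xa\ge\varphi-3\eps\quad\text{on }\overline Q\times S^1,
\label{eq:a1}\\
a(x,\rf_e\xi)\ge a(x,\xi)\quad\text{if }x\in e\text{ and }\xi\cdot\nn_e\le0 .
\label{eq:a2}
\end{gather}
\end{lem}

\begin{proof}
Choose $t_0$ with $\eps t_0>C$. By Lemma \ref{lem:vertex}, a sequence of
$\rho$-rays of length $t_0$ with $\rho\to0$ has a subsequence converging to a
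ray. So, for $\rho$ small, $\int_0^{t_0}(\varphi-2\eps)\le0$ on all $\rho$-rays.
Let $V(x,\xi)$ be the supremum of $\int(\varphi-2\eps)$ over the $\rho$-rays of
any length that end at $(x,\xi)$. This function is bounded and lower
semicontinuous. By prolonging $\rho$-rays, we see that
$\xi\cdot\nabla_xV\ge\varphi-2\eps$ in the sense of distributions near
$\overline Q$, and that \eqref{eq:a2} holds for $V$ when $\dist(x,e)<\rho$.

We first mollify in $x$, which makes $\nabla_xV$ bounded. We then convolve in
$\xi$ with a Poisson kernel close to the identity. This gives \eqref{eq:a1}. Both
steps preserve \eqref{eq:a2}. For the second one, note that a function on the
circle that is odd under $\rf_e$ and non-negative on one half has a Poisson
integral that is non-negative on the corresponding half-disc.
\end{proof}

\begin{prop}\label{prop:stable}
If $Q$ satisfies \eqref{eq:rays}, then for all $\Omega$ close enough to $Q$ in
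$\Bc$, every limit measure $\mu$ of $\Omega$ satisfies $\mu(\varphi)\le4\eps$.
\end{prop}

\begin{proof}
Suppose that this fails for quasimodes. A diagonal argument gives
$\Omega_n\to Q$ and $u_n\in H^1_0(\Omega_n)$ satisfying \eqref{eq:quasi}, with a
semiclassical measure such that $\mu(\varphi)\ge4\eps$. Theorem
\ref{thm:reflection} of the appendix and \eqref{eq:a2} imply
$\mu(\xi\cdot\nabla_xa)\le0$. This contradicts \eqref{eq:a1}.

For trajectories, we add to $a$ a function $X(x)\cdot\xi$, where $X$ is a smooth
vector field with $X\cdot\nn_e>0$ on each edge. We take $X$ so small that
$\xi\cdot\nabla_xa\ge\varphi-4\eps$ near $\overline Q$. The quotient
\[
\frac{a(x,\xi-2(\xi\cdot\nn)\nn)-a(x,\xi)}{|\xi\cdot\nn|}
\]
extends continuously to $\xi\cdot\nn\le0$. It is positive when $x\in e$ and
$\nn=\nn_e$, hence also for nearby $(x,\nn)$. So $a$ increases at every reflection
in $\Omega$, and $\int_0^t\varphi\le4\eps t+C$ on all trajectories of $\Omega$.
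\end{proof}

\section{Equidistribution}\label{sec:equi}

In this section we construct polygons that satisfy \eqref{eq:rays}.

\subsection{Preliminary reduction}
Let $P$ be a polygon in one of our two classes. Let $G$ be the group generated by
the reflections in the lines $x_2=0$ and $x_2=L$ (in the class $\Bc$, the trivial
group). For a vertex $v$, let $D_v$ consist of $\pm\pi/2$ and of the arguments of
the non-zero vectors $gw-v$, where $g\in G$ and $w$ is a vertex. Let
$\alpha_1,\alpha_2$ be the arguments of the two edges issued from $v$.

We say that $P$ is in \emph{general position} if no angle is flat, no free edge
is horizontal, and there is no relation
\begin{equation}\label{eq:relation}
\alpha'\pm\alpha\equiv\pi+2k_1\alpha_1+2k_2\alpha_2\pmod{2\pi},
\qquad\alpha,\alpha'\in D_v,
\end{equation}
with integers $k_1,k_2$ such that $k_i\ne0$ for some free edge $i$. In $\Br$, the
corners of $R$ are counted as vertices.

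\begin{lem}\label{lem:general}
Polygons in general position are dense.
\end{lem}

\begin{proof}
We keep the corners of $R$ fixed and move the other vertices. We first add
vertices so that each free edge has a movable endpoint. It suffices to show that
each of the countably many relations holds only on a null set of positions.

Each angle in \eqref{eq:relation} is constant, or is the argument of an affine
function of the positions that is onto $\RR^2$. If the relation holds on a set of
positive measure, then by analyticity it holds on the complement of the zero sets
of these functions, which is connected. Say that the edge $[v,w_1]$ is free and
$k_1\neq0$. Along a small generic loop around $\{w_1=v\}$, the right-hand side
changes by $\pm4\pi k_1$. The argument of $gw-v$ changes only if
$\{gw=v\}=\{w_1=v\}$. In that case either $gw=w_1$ identically, or $w=w_1$ and
$gv=v$, so that this argument is $\pm\alpha_1$. Hence both $\alpha$ and $\alpha'$
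are equal to $\pm\alpha_1$, and the terms in $\alpha_1$ cancel. We are left with
$2k_2\alpha_2\equiv\pi$. This is impossible, since $\alpha_2$ is either
non-constant or in $\pi\ZZ$.
\end{proof}

For the rest of the section we fix $P$ in general position, $\eps>0$, and a real
$\varphi\in C^\infty_c(\RR^2\times S^1)$ such that
\[
\operatorname{supp}\varphi\cap\Tc=\emptyset,\qquad m_P(\varphi)=0 .
\]
In the interior of each free edge we choose a closed segment of rational length
that leaves out only points within distance $r$ of the vertices. Let $I$ be the
union of these segments. A \emph{free ray} is a piece of a ray of $P$ with no
reflection in the interior of $I$. Its \emph{isometry} is the product of the
affine reflections that it undergoes; it maps the initial line to the final line.

\begin{lem}\label{lem:free}
For $r$ small, free rays have a bounded number of reflections on free edges.
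Moreover, $|\int\varphi|$ is bounded on free rays, and the free rays of length at
most $t$ have at most $C(1+t)^C$ different isometries.
\end{lem}

\begin{proof}
Fix disjoint discs around the vertices, each meeting only two edges. Call
\emph{stay} a maximal time interval spent in one disc that contains a reflection
on a free edge. By Lemma \ref{lem:vertex}, the first claim follows if, for $r$
small, a free ray has at most two stays.

Otherwise we let $r\to0$ and consider three successive stays. We may assume that
the middle one is near a fixed vertex $v$, with a fixed list of reflections from
its first to its last one on a free edge. Between two stays there are only
reflections on horizontal sides. Unfolding them, we see that the outgoing
direction converges, along a subsequence, to some $\alpha'\in D_v$. Likewise the
incoming direction converges to $\alpha+\pi$ with $\alpha\in D_v$. The reflections
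act on arguments by $\beta\mapsto2\alpha_i-\beta$, and they alternate. This gives a
relation \eqref{eq:relation}, which is a contradiction.

The bound on isometries follows, since reflections on the horizontal sides
alternate and are separated by a time at least $L$. Finally, consider a piece with
no reflection on a free edge. On it $\xi_1$ is constant. If $|\xi_1|$ is small,
$\varphi$ vanishes on this piece except on its first and last segments. Otherwise
the piece has bounded length.
\end{proof}

We fix such an $r$. Let $2c_0>0$ be a lower bound for the distance between each
segment of $I$ and the other edges of $P$.

\subsection{Adding notches}
Fix a small $\delta>0$. Divide $I$ into $N$ \emph{cells} of equal length $\ell$,
numbered along $\p P$. On the outer side of cell $j$ we glue a closed triangle,
called a \emph{notch}, with base angles $\kappa_j$ and $2\kappa_j$. Its two new
sides are its \emph{faces}. The $\kappa_j$ are independent and uniform in
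$(0,\delta)$. The resulting polygon $Q$ is in the same class as $P$, at distance
$O(\delta)$ from it. We will take $N$ large. Constants may depend on all the
previous choices, but not on $N$.

Let $e$ be a free edge of $P$. On a ray of $Q$, consider a maximal string of
consecutive reflections on the edges of $Q$ that replace $e$, and assume that it
involves a face. The normals of these edges and $\nn_e$ make acute angles with
each other. Hence each reflection increases the component of $\xi$ along all of
them, and no edge is used twice. The height above $e$ is thus a convex function
of time, and it is non-positive at each reflection. Between the first and the
last reflection there are two possibilities.
\begin{itemize}
\item[-] The ray stays in one notch $j$. We call the string a \emph{visit} to $j$.
\item[-] The ray runs along $e$ between two different endpoints of cells, and is
reflected by a face at both ends. We count this as two visits, separated by a
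\emph{glide}.
\end{itemize}
A visit at the common point of two notches may be attributed to either of them. A
visit to $j$ lasts a time $O(\ell)$. It is described by a list $\omega$ of distinct
edges touching the notch $j$, at least one of which is a face. The product
$g_\omega$ of the corresponding affine reflections depends only on
$\kappa_{j-1},\kappa_j,\kappa_{j+1}$.

A \emph{flight} is the part of a ray between two successive visits. Up to two end
pieces of length at most $\ell$, it is a free ray of $P$. So
$|\int\varphi|\le C_0$ on any piece of a ray without visits. A flight is a glide or
has length at least $c_0$, and two successive flights cannot both be glides.

A \emph{state} is a pair $\sigma=(j,\Lambda)$, where $\Lambda$ is an oriented line
passing within distance $\ell$ of cell $j$.

\begin{lem}\label{lem:fan}
Fix a state $(j,\Lambda)$ and a list $\omega$. The direction of $g_\omega\Lambda$
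has a bounded density. For any point $z$ at distance at least $c_0/2$ from cell
$j$ and any $t>0$,
\[
\PP\big(\dist(z,g_\omega\Lambda)\le t\big)\le Ct .
\]
\end{lem}

\begin{proof}
Choose a notch $i$ with a face in $\omega$ and fix the other angles. The argument
of $g_\omega\Lambda$ is an affine function of $\kappa_i$, with slope $\pm2$, $\pm4$
or $\pm6$. Each mirror passes through a fixed point at distance $O(\ell)$ from the
cell. Hence the signed distance from $g_\omega\Lambda$ to the midpoint of the cell
is $O(\ell)$, together with its derivative in $\kappa_i$. It follows that the
signed distance to $z$ can be small only on a bounded number of intervals, on which
its derivative is bounded away from zero.
\end{proof}

\subsection{A random billiard}
Let $\Sigma$ be the set of states $(j,\Lambda)$ such that $\Lambda$ leaves $P$
transversally through an interior point of cell $j$. We follow the billiard
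trajectory from this point. It hits one face or both. The list of faces depends only
on the side on which $\Lambda$ passes three points: the apex of the notch, and the
mirror image of each endpoint of the cell in the face that does not contain it.

As $\kappa_j$ varies, these points move at a speed comparable to $\ell$. The last
two move on circles of radius $\ell$. If the cell is $[0,\ell]\times\{0\}$, the apex
moves on the hyperbola $3X^2-Y^2=2\ell X$. So the list changes at most six times,
and
\begin{equation}\label{eq:conic}
\PP(\Lambda\text{ passes within }t\text{ of one of the three points})
\le C\sqrt{t/\ell}.
\end{equation}

The trajectory comes back into $P$ through the same cell, at a vector
$Z\in M:=I\times(0,\pi)$, the second coordinate being the angle with $I$. It goes on
until it reaches $I$ again, and this defines $\sigma^+\in\Sigma$. By Lemmas
\ref{lem:free} and \ref{lem:fan}, $\sigma^+$ is almost surely well defined. Let
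$\Phi(Z)$ be the integral of $\varphi$ from $Z$ to this return. Drawing a new angle
at each step, we get a Markov chain $\sigma_1,Z_1,\sigma_2,Z_2,\dots$

\begin{lem}\label{lem:markov}
There is a constant $C_1$ such that, for all large $N$, there is a function
$\psi:\Sigma\to[-C_1,C_1]$ with
\[
\EE\big[\Phi(Z)+\psi(\sigma^+)\big]\le\psi(\sigma)+\eps
\qquad\text{for all }\sigma\in\Sigma .
\]
\end{lem}

\begin{proof}
It suffices to find $n$ such that $\frac1n\sum_{i\le n}\EE\,\Phi(Z_i)\le\eps$ for
all $\sigma_1$ and all large $N$. Indeed, we can then take
$\psi(\sigma_1)=\sum_{i\le n}(1-\frac in)\EE\,\Phi(Z_i)$. If there is no such $n$,
we choose a sequence of counterexamples with $n,N\to\infty$. We may assume that the
average of the laws of $Z_1,\dots,Z_n$ converges to a measure $\varpi$ on
$\overline M$.

Let $F$ be the first return map to $M$ of the billiard in $P$. Both $F$ and $\Phi$
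are continuous on the open set $M'$ of vectors whose trajectory reaches the
interior of $I$ before meeting a vertex or an endpoint of $I$. For each $x$, we
have $(x,\alpha)\in M'$ for all but countably many $\alpha$. Given $\sigma_i$, the
base point of $Z_i$ is known up to $\ell$ and its angle has a bounded density. Hence
\begin{equation}\label{eq:dom}
\varpi\le C\,\varpi_I\otimes d\alpha,
\end{equation}
where $\varpi_I$ is the projection of $\varpi$ on $I$. Therefore $\varpi(M')=1$ and
$\varpi(\Phi)\ge\eps$. We will show that $\varpi$ is the normalized measure
$\varpi_0=c\sin\alpha\,dx\,d\alpha$. Almost every trajectory of $P$ meets $I$, so
$\varpi_0(\Phi)$ is a multiple of $m_P(\varphi)=0$. This will be a contradiction.

\emph{Stationarity.} Consider a trajectory that $I$ would reflect at the angle
$\alpha$, and that enters a notch at the relative position $y\in(0,1)$. It comes out
at an angle $\Theta(\alpha,y,\kappa)$ that does not depend on $\ell$. For
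$\phi\in C(\overline M)$ we set
\[
\phi^*(x,\alpha,y)=\EE\,\phi(x,\Theta(\alpha,y,\kappa)),\qquad
\Kc\phi(z)=\int_0^1\phi^*(Fz,y)\,dy .
\]
The function $\phi^*$ is continuous, since only finitely many $\kappa$ are singular
for given $(\alpha,y)$. So $\Kc\phi$ is continuous on $M'$. The Markov operator
$\Kc$ preserves $\varpi_0$, because $F$ does and because the billiard in a notch
preserves $\sin\alpha\,dy\,d\alpha$.

We have $\EE[\phi(Z_{i+1})\,|\,Z_i]=\phi^*(FZ_i,y_i)+o(1)$, where $y_i$ is the
relative position of $FZ_i$ in its cell. We claim that
\begin{equation}\label{eq:micro}
\EE\big[\phi^*(FZ_i,y_i)-\Kc\phi(Z_i)\,\big|\,\sigma_i\big]\to0,
\end{equation}
uniformly in $\sigma_i$. Along any sequence of states with $N\to\infty$, we may
assume that the cell tends to a point $x$, that the incoming direction converges,
and that the at most seven intervals of $\kappa$ on which the list of faces is
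constant converge. On each interval, by the proof of Lemma \ref{lem:fan}, the
outgoing line converges in $C^1$ to a line that turns around $x$ at a non-zero
constant speed. Outside a closed countable set of $\kappa$, the limit vector lies in
$M'$. There, the abscissa of $FZ_i$ on $I$ converges locally in $C^1$ to a function
with non-vanishing derivative. Since $\ell\to0$, $y_i$ becomes uniform and
independent of $\kappa$. This proves \eqref{eq:micro}, and hence
$\varpi(\Kc\phi)=\varpi(\phi)$.

\emph{Uniqueness.} The measure $\varpi_I$ is also the projection of $F_*\varpi$. By
\eqref{eq:dom} it is absolutely continuous, and therefore $\varpi=p\,\varpi_0$ for
some $p\in L^1$. Let $z$ have law $\varpi_0$ and let $z'$ be its successor under
$\Kc$. Stationarity means that $\EE[p(z)\,|\,z']=p(z')$. As $z$ and $z'$ have the
same law, Jensen's inequality for $\sqrt{1+p^2}$ forces $p(z)=p(z')$ almost surely.

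For small $\kappa$, a single reflection turns the angle by $2\kappa$ in one sense or
by $4\kappa$ in the other, according to the face. So $\Theta(\alpha,\cdot,\cdot)$
has a positive density on an interval around $\alpha$, locally uniformly in
$\alpha$. It follows that $p$ depends only on the base point and that $p\circ F=p$.
On $M'$, the base points of $z$ and $Fz$ are local coordinates. Hence $p$ is
constant on each segment of $I$.

Let $O\subset P\times S^1$ be the open set of points whose forward or backward
trajectory reaches the interior of $I$ before any vertex or endpoint of $I$.
Following trajectories, we extend $p$ to a locally constant function on $O$. By
Lemma \ref{lem:free}, a half-trajectory that never meets $I$ or a vertex lies in
$\Tc$. So the complement of $O$ in the connected three-dimensional set
$P\times\{\xi_1>0\}$ is covered by countably many segments, and does not disconnect
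it. Thus $p$ is constant and $\varpi=\varpi_0$.
\end{proof}

\subsection{Bounding one step}
We now turn to the rays of $Q$, in which each notch keeps its angle. We will follow
them with finitely many lines, which are allowed to branch near vertices. Set
\[
T=\lceil\log^2N\rceil,\qquad\varrho=N^{-5/4},
\]
and write $X\lesssim Y$ for $X\le CT^CY$. A flight is \emph{short} if its length is
at most $T^2$. The distance between two oriented lines is the distance between their
directions plus the absolute difference of their signed distances to the origin. An
isometry $g$ multiplies it by at most $1+|g(0)|$. If $g$ is the product of the
reflections along a ray of length $t$, then $|g(0)|\le t+C$.

A state $\sigma=(j,\Lambda)$ is \emph{regular} if $\sigma\in\Sigma$ and $\Lambda$ is
at distance at least $T^3\varrho$ from both endpoints of the cell.

Given $\kappa_{j-1},\kappa_j,\kappa_{j+1}$, a \emph{move} from $\sigma$ is a triple
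$(\omega,g,j')$ with the following property. For some values of the other angles,
some ray arrives along a line $\varrho$-close to $\Lambda$, visits $j$ with the list
$\omega$, makes a short flight with isometry $g$, and then visits $j'$. The
\emph{weight} $w\le C_0$ of the move is the supremum of $\int\varphi$ over these
flights. The \emph{successor} is $\sigma'=(j',gg_\omega\Lambda)$.

The line along which such a ray arrives at $j'$ is $CT^2\varrho$-close to
$gg_\omega\Lambda$. It passes through an endpoint of cell $j'$ or defines an element
of $\Sigma$. Hence $\sigma'$ is a state, and it is regular unless its line passes
within $T^3\varrho$ of an endpoint of cell $j'$.

\begin{lem}\label{lem:step}
The following bounds hold uniformly in the state $\sigma$.
\begin{enumerate}
\item For each $j'$, the expected number of moves to $j'$ is $\lesssim N^{-1}$.
\item The expected number of moves with an irregular successor is
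$\lesssim N^{-1/4}$.
\item The number of moves with a regular successor is always $\lesssim1$.
\item Let $\sigma$ be regular. Outside an event of probability $\lesssim N^{-1/8}$,
at most one move has a regular successor. This successor is $\sigma^+$, and the
weight is at most $\Phi(Z)+\eps$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:free} there are $\lesssim1$ pairs $(\omega,g)$. A line crosses
transversally a bounded number of cells, which gives (3).

For a glide, $g_\omega\Lambda$ must be parallel to the edge up to an angle
$C\varrho$. This has probability $O(\varrho)$. For any other flight, the image of
cell $j'$ by $g^{-1}$ is at distance at least $c_0/2$ from cell $j$. We apply Lemma
\ref{lem:fan} to its midpoint with $t=2\ell$ to get (1). We apply it to its
endpoints with $t=T^3\varrho$ and sum over $j'$ to get (2), since
$N\varrho=N^{-1/4}$.

For (4), we discard the event in \eqref{eq:conic} with $t=T\varrho$. We also discard
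the event that, for some $\omega$ and some isometry $g$ of a free ray of length at
most $2T^2$, one of the following happens:
\begin{itemize}
\item[-] $gg_\omega\Lambda$ makes an angle at most $N^{-1/8}$ with an edge of $P$;
\item[-] it passes within $T^3\varrho$ of a point $v$ that is a vertex of $P$ or an
endpoint of $I$, with $g^{-1}v$ at distance at least $c_0/2$ from cell $j$.
\end{itemize}
By \eqref{eq:conic} and Lemma \ref{lem:fan}, the total probability is
$\lesssim N^{-1/8}$.

Outside these events, a ray that realizes a move hits the same faces as the
trajectory issued from $\sigma$, and both come out through cell $j$. We deform the
first outgoing line into the second one through lines that cross this cell. Up to
its return to $I$, no intermediate trajectory meets a vertex or an endpoint of $I$,
because the first one to do so would give a discarded event. So the two flights hit
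the same edges and end on the same segment of $I$. A regular successor must then be
$\sigma^+$. The two flights have $\lesssim1$ reflections, at times that differ by
$\lesssim N^{1/8}\varrho$. Hence the two integrals of $\varphi$ differ by $o(1)$.
\end{proof}

\subsection{Summing over itineraries}
Two cells $j,j'$ are \emph{neighbours} if $|j-j'|\le2$. A string of cells is
\emph{fresh} if no two of its terms are neighbours. A \emph{fresh chain} is a
sequence of moves $\sigma_1\to\dots\to\sigma_{n+1}$ such that the cells of
$\sigma_1,\dots,\sigma_n$ form a fresh string. Its moves depend on disjoint sets of
angles.

\begin{lem}\label{lem:chains}
There is $\beta_0>0$, independent of $N$, such that for $\beta\in\{0,\beta_0\}$, any
state $\sigma_1$ and any $n\le T$,
\[
\EE\sum_{\text{fresh chains}}\exp\Big(\beta\sum_{i=1}^n(w_i-3\eps)\Big)
\le CN^{1/8}.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:markov}, the variable
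$D=\Phi(Z)+\psi(\sigma^+)-\psi(\sigma)-2\eps$ is bounded and has mean at most
$-\eps$. So $\EE\,e^{\beta D}\le1$ for small $\beta\geq 0$. Set $H=e^{\beta\psi}$ on
regular states and $H=N^{1/8}$ on the others. For large $N$ we have
\[
\EE\sum_{\text{moves from }\sigma}e^{\beta(w-3\eps)}H(\sigma')
\le(1+N^{-1/10})H(\sigma).
\]
Indeed, by Lemma \ref{lem:step}, the irregular successors contribute
$\lesssim N^{-1/8}$. The regular ones contribute $\lesssim1$ in all cases. If
$\sigma$ is regular, they contribute at most $H(\sigma)$ plus an error
$\lesssim N^{-1/8}$. We iterate this inequality $n$ times, using independence. The
claim follows since $H$ is bounded below.
\end{proof}

Let $\mathbf j=(j_1,\dots,j_n)$ be a fresh string with $1\le n\le T$.
\begin{itemize}
\item[-] It is \emph{heavy} if some ray visits successively $j_1,\dots,j_n$ and
some $j_{n+1}$, with short flights on which the total integral of $\varphi$ exceeds
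$4\eps T$.
\item[-] It is \emph{trapped} if some ray visits successively
$j_0,j_1,\dots,j_{n+1}$, with short flights, where each of $j_0$ and $j_{n+1}$ is a
neighbour of some term of $\mathbf j$.
\end{itemize}
Let $A_{\mathbf j}$ be the event that $\mathbf j$ is heavy or trapped for some values
of the $\kappa_i$ with $\dist(i,\mathbf j)\ge2$. It depends only on the remaining
angles.

\begin{lem}\label{lem:events}
For every cell $j$, we have
$\sum_{\mathbf j\ni j}\PP(A_{\mathbf j})\lesssim N^{-1/4}$.
\end{lem}

\begin{proof}
The pieces of rays involved have length $O(T^3)$. Suppose that a line is
$\varrho T^{-4}$-close to such a ray at some time. Then its images under the
reflections of the ray stay $\varrho$-close to it, and the itinerary of the ray is a
chain of moves.

For heavy strings, we use a fixed set of at most $N^4$ initial states that is dense
at the scale $\varrho T^{-4}$. By Lemma \ref{lem:chains} with $\beta=\beta_0$, the sum
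of the probabilities over all strings is at most $CTN^5e^{-\beta_0\eps T}$. This is
smaller than any power of $N$.

For trapped strings with $n\ge2$, fix $n$ and an index $a<n$ such that
$j\in\{j_a,j_{a+1}\}$. Consider the flight from $j_a$ to $j_{a+1}$. There are
$\lesssim N$ choices for its two cells and its isometry. For each choice, its initial
line lies in a set of diameter $O(\ell)$: it passes near two cells that are $c_0/2$
apart after unfolding, or it is the line of a glide. So $\lesssim N^{3/2}$ fixed
choices approximate all these flights at the scale $\varrho T^{-4}$.

Each choice gives a state at $j_{a+1}$ and, reversing time, a state at $j_a$. The ray
gives two fresh chains from these states, which end at the cells $j_n$ and $j_1$ and
use disjoint sets of angles. By Lemma \ref{lem:chains} with $\beta=0$, the expected
number of such pairs is $O(N^{1/4})$. The angles attached to $j_1$ and to $j_n$ have
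not been used yet, and they are independent of each other. By Lemma
\ref{lem:step}(1), each end has a move to one of the at most $5T$ neighbours of
$\mathbf j$ with probability $\lesssim N^{-1}$. The total is
\[
\lesssim N^{3/2}\cdot N^{1/4}\cdot N^{-2}=N^{-1/4}.
\]

For $n=1$, the incoming flight starts from a neighbour of $j$. So
$\lesssim N^{1/2}$ states suffice, and each contributes $\lesssim N^{-1}$.
\end{proof}

\subsection{Choosing the angles}
We use the local lemma in the following form (\cite[Lemma 5.1.1]{AS} with
$x_i=2\PP(A_i)$). Suppose that each of finitely many events $A_i$ is independent of
the family of those with index outside a set $\Gamma_i\ni i$, and that
$\sum_{k\in\Gamma_i}\PP(A_k)\le\frac14$. Then, with positive probability, none of
them occurs.

\begin{prop}\label{prop:polygon}
Let $P$ be in general position, let $\varphi$ vanish near $\Tc$ with
$m_P(\varphi)=0$, and let $\eps>0$. There are polygons $Q$, arbitrarily close to $P$
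and in the same class, that satisfy \eqref{eq:rays}.
\end{prop}

\begin{proof}
The event $A_{\mathbf j}$ is independent of the family of the $A_{\mathbf j'}$ such
that $\mathbf j'$ contains no neighbour of a term of $\mathbf j$. By Lemma
\ref{lem:events}, the probabilities of the other events add up to
$\lesssim N^{-1/4}$. For $N$ large, we can thus choose the angles so that no string is
heavy or trapped.

Let $j_1,\dots,j_n$, with $n\le T$, be successive visits of a ray, each followed by a
short flight. We claim that they split into at most two fresh strings. Let
$(j_1,\dots,j_a)$ be the longest fresh initial string and $(j_{a+1},\dots,j_b)$ the
longest fresh string that follows. Suppose that $b<n$, and extend the second string
backwards as far as it stays fresh. It cannot reach $j_1$, by the maximality of $a$.
The extended string is then trapped, which proves the claim. So the integral of
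$\varphi$ over these $n$ flights is at most $8\eps T$.

A piece of ray of length $t$ contains $n\le2t/c_0+1$ flights, of which at most
$t/T^2$ are not short. The others can be grouped into at most $n/T+t/T^2+1$ blocks as
above. Therefore
\[
\int_0^t\varphi\le8\eps T\Big(\frac nT+\frac t{T^2}+1\Big)
+C_0\Big(\frac t{T^2}+2\Big)+C\ell(n+1).
\]
For $N$ large, this is at most $(16/c_0+1)\eps t$ plus a constant. Since $c_0$ does
not depend on $\eps$ and $\delta$ is arbitrary, the proposition follows.
\end{proof}

\section{Concentration}

We now produce exceptional eigenfunctions. We measure their horizontal energy by
\[
q(u)=\|\p_1u\|^2/\|\nabla u\|^2 .
\]
Let $P\in\Br$ be in general position and let $J=[1,c_1]$ with $c_1>1$. The Dirichlet
operator $H_c=-c\,\p_1^2-\p_2^2$ on $P$ is unitarily equivalent to the Laplacian on
the polygon $P_c\in\Br$ obtained by dividing $x_1$ by $\sqrt c$.

\subsection{Stretching the billiard}
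The next lemma, and its proof by complex stretching, are due to Li-Zworski \cite{LZ}
in the case of elliptical wings. We adapt the argument to polygons.

\begin{lem}\label{lem:LZ}
As $k\to\infty$, the distance from $\frac{k^2\pi^2}{L^2}+\frac{c\pi^2}{B^2}$ to the
spectrum of $H_c$ tends to $0$ in measure on $J$.
\end{lem}

\begin{proof}
Let $h=L/k\pi$. Let $v$ be the normalized function
$\sin(\pi x_1/B)\sin(x_2/h)$ on $R$, extended by zero. For $\im z>0$, $\re c>0$ and
$\im c\le0$, set $U=(H_c-h^{-2}-z)^{-1}v$, also extended by zero. The energy identity
gives
\[
|\im c|\,\|\p_1U\|^2+\im z\,\|U\|^2\le\|U\| .
\]
Fix $c$ with $\im c<0$. Then $U$, $\p_1U$ and $h\p_2U$ are bounded in $L^2$.

We claim that $U\to0$ in $L^2(P\setminus R)$. In this open set $\p_1U$ solves the
homogeneous equation, so $h\nabla\p_1U$ is locally bounded in $L^2$. We multiply the
equation by $h^2\chi\p_2\overline U$ and by $h^2\chi\overline U$, where $\chi$ is a real
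test function in $P\setminus R$. Integration by parts gives
\[
\int\p_2\chi\,(|h\p_2U|^2+|U|^2)\to0,\qquad\int\chi\,(|h\p_2U|^2-|U|^2)\to0 .
\]
So any weak limit of $|U|^2dx$ is locally invariant under vertical translations. We
cut $P\setminus R$ into trapezoids along the vertical lines through the vertices. The
bound on $\p_1U$ prevents concentration on these lines. The top and bottom of a
trapezoid lie on free edges, which are not horizontal. By the Poincar\'e inequality on
horizontal segments, the mass within distance $t$ of them is $O(t^2)$ away from the
cuts. By vertical invariance, the limit vanishes. This proves the claim.

The coefficient of $\sin(x_2/h)$ in $U(x_1,\cdot)|_{(0,L)}$ is bounded in
$H^1(\RR)$. By the claim, its weak limits lie in $H^1_0(-B,0)$. They solve the
equation obtained by separating variables in $R$. Hence
\[
\langle U,v\rangle\to(c\pi^2/B^2-z)^{-1}.
\]
The left-hand side is holomorphic in $c$ and bounded by $1/\im z$ in the quadrant. So
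the convergence also holds in the weak-$*$ sense on the boundary interval $J$. This is
true for all $z$. Let $\pi_{k,c}$ be the spectral measure of $v$ for $H_c-h^{-2}$.
Then $dc\otimes\pi_{k,c}$ converges weakly to $dc\otimes\delta_{c\pi^2/B^2}$, and the
lemma follows.
\end{proof}

\subsection{Avoiding crossings}

\begin{prop}\label{prop:simple}
Let $0<s<\frac12$ and $E_0>0$. The billiards that have a simple eigenvalue $E>E_0$
whose eigenfunction satisfies $q(u)=s$ are dense in $\Br$.
\end{prop}

\begin{proof}
Take $P$ as above and $c_1$ close to $1$. Let $E_j(c)$ be the ordered eigenvalues of
$H_c$. By analytic perturbation theory, for all but finitely many $c\in J$, the
function $q$ is constant on the corresponding eigenspace of $P_c$, with value
$q_j(c)=cE_j'(c)/E_j(c)$. Weyl's law gives $E_j(c_1)/E_j(1)\to\sqrt{c_1}$. So
$q_j>s$ somewhere on $J$ for all large $j$.

We show, as in \cite{Has,LZ}, that $q_j<s$ somewhere for infinitely many $j$.
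Otherwise, consider the indices $j$ for which
$E_j(c)-\frac{k^2\pi^2}{L^2}-\frac{c\pi^2}{B^2}$ takes a value in $[-1,1]$. There are
$O(k^2)$ of them, and these functions have derivatives at least $k^2/C$. The set of
$c$ where one of them lies in $[-t,t]$ then has measure $O(t)$, uniformly for large
$k$. This contradicts Lemma \ref{lem:LZ}.

Fix such a large $j$. It remains to join the two values of $c$ without meeting a
multiple eigenvalue. This is the non-crossing rule (see \cite{Tey}), whose proof we
recall. Let $u_1,u_2$ be real orthonormal eigenfunctions for $E_j(c)$, and let
$f_1,f_2$ be their normal derivatives on a small segment inside a free edge. They are
analytic, and linearly independent by unique continuation. A non-trivial combination of
$f_1f_2$ and $f_1^2-f_2^2$ is a product of two non-trivial combinations of $f_1$ and
$f_2$, so it is not zero. By compactness, there are smooth vector fields
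$V_1,\dots,V_m$, supported near this segment, such that the vectors
\[
\Big(\int f_1f_2\,V_i\cdot\nn,\ \int(f_1^2-f_2^2)\,V_i\cdot\nn\Big)
\]
span $\RR^2$ for all $c\in J$ and all such pairs.

We deform $P$ by $\mathrm{id}+\sum p_iV_i$ before stretching. The spanning property
persists for small $p$. Near a point $(c,p)$ where $E_j$ has multiplicity $d\ge2$, the
nearby eigenvalues are those of a smooth symmetric $d\times d$ matrix $(M_{ab})$. By
Hadamard's formula, $M_{12}$ and $M_{11}-M_{22}$ have independent differentials. So the
multiplicity stays equal to $d$ only inside a submanifold of codimension two. The closed
set where $E_j$ is multiple is thus covered by countably many such submanifolds, and its
complement is dense and connected. On this complement, $q$ is continuous and takes values
on both sides of $s$.
\end{proof}

\section{Classification of limit measures}

We can now assemble the preceding results.

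\begin{thm}\label{thm:main}
For $\Omega$ in a residual subset of $\Bc$, the only limit measure is $m_\Omega$. For
$\Omega$ in a residual subset of $\Br$, every limit measure has the form
\[
(1-\theta)\,m_\Omega+\theta\,\mu_{bb},\qquad 0\le\theta\le1,\quad\mu_{bb}(\Tc)=1,
\]
and every $\theta\in[0,1]$ is attained by a sequence of eigenfunctions.
\end{thm}

\begin{proof}
We work in either class. Choose a countable set $\mathcal D$ of real functions in
$C_c^\infty(\RR^2\times S^1)$ such that, for every open set $O$, those supported in $O$
are uniformly dense in $C_c(O;\RR)$. For $\varphi_1,\varphi_2\in\mathcal D$, set
\[
\varphi_\Omega=m_\Omega(\varphi_2)\varphi_1-m_\Omega(\varphi_1)\varphi_2 .
\]
This function depends continuously on $\Omega$. For rational $\eps>0$, let
$\mathcal E$ be the set of $\Omega$ such that the supports of $\varphi_1,\varphi_2$ avoid
$\Tc$ and some limit measure satisfies $\mu(\varphi_\Omega)>5\eps$.

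The condition on the supports is open. An open set that meets $\mathcal E$ thus contains
a polygon $P$ in general position that satisfies this condition. We apply Proposition
\ref{prop:polygon} to $\varphi_P$, with $Q$ close to $P$, and then Proposition
\ref{prop:stable}. This gives a non-empty open subset on which $\mu(\varphi_P)\le4\eps$
and $|\varphi_\Omega-\varphi_P|\le\eps$. So $\mathcal E$ is nowhere dense.

Let $\Omega$ be outside the countably many sets $\mathcal E$. Every limit measure then
satisfies $m_\Omega(\varphi_2)\mu(\varphi_1)=m_\Omega(\varphi_1)\mu(\varphi_2)$ for all
test functions supported away from $\Tc$. Hence it is proportional to $m_\Omega$ outside
$\Tc$. This proves the classification.

A simple eigenvalue and its eigenfunction, seen in $H^1(\RR^2)$, depend continuously on
$\Omega$. By Proposition \ref{prop:simple}, for each rational $s\in(0,\frac12)$ and each
$n$, an open dense subset of $\Br$ has an eigenfunction with $E>n$ and $|q(u)-s|<1/n$. In
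the intersection of these sets, every $s\in[0,\frac12]$ is the limit of $q$ along a
sequence of eigenfunctions. Let $\mu$ be a semiclassical measure of this sequence. We have
$\int\xi_1^2\,d\mu\le s$ and $\int\xi_2^2\,d\mu\le1-s$, and both are equalities because
$|\xi|=1$. Hence $(1-\theta)/2=s$.
\end{proof}

Theorem \ref{thm:intro} follows, since residual sets are dense and the stadia belong to
$\Br$. Ergodicity comes from Birkhoff's theorem and $m_\Omega(\Tc)=0$. We state separately
what is obtained when there is no rectangle.

\begin{cor}\label{cor:ue}
A generic $\Omega\in\Bc$ has no periodic trajectory, and all its long trajectories
equidistribute uniformly. For every non-empty open set $\omega\subset\Omega$, there exist
$E_0$ and $C$ such that, for $E>E_0$ and $u$ in the domain of the Dirichlet Laplacian,
\[
\|u\|_{L^2(\Omega)}\le C\big(E^{-1/2}\|(\Delta-E)u\|_{L^2(\Omega)}
+\|u\|_{L^2(\omega)}\big).
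\]
\end{cor}

\begin{proof}
The failure of any of these statements would give a limit measure different from
$m_\Omega$.
\end{proof}

\begin{rem}
The perturbations of Section \ref{sec:equi} do not move $R$. So the classification is also
generic among the billiards with a prescribed rectangle. The length $B$ is varied only to
attain the values of $\theta$.
\end{rem}

\begin{rem}
The width $o(\sqrt E)$ cannot be replaced by $O(\sqrt E)$, as a plane wave multiplied by a
cutoff function shows.
\end{rem}

\begin{appendix}

\section{The reflection law near a polygon}

Let $\Omega_n\to Q$ in $\Bc$, where $Q$ is a polygon. Let $u_n\in H^1_0(\Omega_n)$ satisfy
\eqref{eq:quasi} in $\Omega_n$ and have the semiclassical measure $\mu$. For an edge $e$ with
unit tangent $\bt_e$, a smooth function $a$ on $\RR^2\times S^1$ and $|\tau|\le1$, we set
\[
a^e(x,\tau)=\frac{a(x,\tau\bt_e+\eta\nn_e)-a(x,\tau\bt_e-\eta\nn_e)}{2\eta},
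\qquad\eta=\sqrt{1-\tau^2},
\]
extended by continuity to $\tau=\pm1$.

\begin{thm}\label{thm:reflection}
There are finite non-negative measures $\nu_e$ on $e\times[-1,1]$ such that, for every
smooth $a$,
\begin{equation}\label{eq:reflection}
\int\xi\cdot\nabla_xa\,d\mu=-\frac12\sum_e\int a^e\,d\nu_e .
\end{equation}
\end{thm}

The function $a$ is not assumed to vanish near the vertices. In the proof we often drop the
index $n$, and we pass to subsequences freely.

Let $\mathbf m$ be the outer normal of $\Omega_n$ and $f=h\p_{\mathbf m}u$. In a Lipschitz
domain, the conditions $u\in H^1_0$ and $\Delta u\in L^2$ imply that $f\in L^2(\p\Omega_n)$
and that Rellich's identity holds (see \cite[Chapter 5]{Nec} and \cite{MS}). With
$\|g\|_{L^2}=o(h)$, we thus have in $\RR^2$
\begin{equation}\label{eq:ext}
(h^2\Delta-1)u=g+hf\,d\sigma,
\end{equation}
where $d\sigma$ is arclength on $\p\Omega_n$. For any real smooth vector field $X$ and
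function $w$,
\begin{gather}
\begin{split}
\int\Big(\re\sum_{j,k}\p_jX_k\,h\p_ju\,h\p_k\bar u
&-\tfrac12\dive X\,(|h\nabla u|^2-|u|^2)\Big)\\
&=\tfrac12\int X\cdot\mathbf m\,|f|^2d\sigma+\re\int g\,X\cdot\nabla\bar u,
\end{split}\label{eq:rellich}\\
\int w\,(|h\nabla u|^2-|u|^2)=\re\int w\,g\bar u-\frac{h^2}2\int\Delta w\,|u|^2 .
\label{eq:energy}
\end{gather}

\begin{lem}\label{lem:apriori}
We have $\|f\|_{L^2(\p\Omega_n)}\le C$ and, for every disc $D_r$ of radius $r\ge h$,
\begin{equation}\label{eq:disc}
\int_{D_r}(|u|^2+|h\nabla u|^2)\le Cr .
\end{equation}
Moreover, $\mu$ is a probability measure on $\overline Q\times S^1$. All this remains true if
$Q$ is any element of $\Bc$.
\end{lem}

\begin{proof}
For the first bound, we use \eqref{eq:rellich} with a fixed $X$ such that
$X\cdot\mathbf m\ge1$ for all large $n$. The right-hand side of \eqref{eq:ext} is then
$O(h^{1/2})$ in the semiclassical space $H^{-1}_h$, so $\mu$ is supported in $|\xi|=1$. No
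mass is lost, because $h\nabla u$ is bounded.

Take the centre of the disc as origin. Set $X=x(r^2+|x|^2)^{-1/2}$ and
$w=r^2(r^2+|x|^2)^{-3/2}$. Then $|X|\le1$, $\nabla X\ge w$, $w+\dive X\le3/r$ and
$|\Delta w|+|\Delta\dive X|\le Cr^{-2}w$. We use \eqref{eq:rellich}, and \eqref{eq:energy} for
both $\dive X$ and $w$, to get
\[
\int w\,(|u|^2+|h\nabla u|^2)\le C+C\frac{h^2}{r^2}\int w\,|u|^2 .
\]
This gives \eqref{eq:disc} when $r/h$ is large, hence for all $r\ge h$.
\end{proof}

Fix an edge $e$. We use coordinates $(X,Y)$ along $(\bt_e,\nn_e)$, with dual variables
$(\tau,\zeta)$. Let $\mathcal G$ be the real span of $C_c^\infty(-1,1)$ and of the functions
$\tau^ke^{-\tau^2}$. A real Schwartz function $b$ on $\RR^2$ is \emph{adapted} to $e$ if
\[
b=B_0(\tau)+\zeta B_1(\tau)\quad\text{on }S^1,\qquad B_0,B_1\in\mathcal G .
\]
We denote by $\check b$ its inverse Fourier transform. The point of the next lemma is that the
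decay holds in a cone slightly larger than a half-plane.

\begin{lem}\label{lem:kernel}
If $b$ is adapted to $e$, there are $c>0$ and a smooth solution of $(\Delta-1)K=\check b$ that
decays rapidly, with its derivatives, in $\{Y\le c|X|\}$. The Fourier transform $M(\tau)$ of
$K(\cdot,0)$ satisfies $\im M=B_1/2$.
\end{lem}

\begin{proof}
With $\eta^2=1-\tau^2$, set
\[
K_0(X,Y)=\frac1{2\pi}\int e^{i\tau X}
\Big(iB_1(\tau)\cos\eta Y-B_0(\tau)\frac{\sin\eta Y}\eta\Big)d\tau .
\]
Then $(\Delta-1)K_0=0$ and $\overline{K_0(-X,-Y)}=-K_0(X,Y)$. This function decays rapidly,
with its derivatives, in $\{|Y|\le1+c|X|\}$. For the part of $B_0,B_1$ supported in $(-1,1)$,
this follows from non-stationary phase. For the Gaussian part the integrand is entire. We move
the contour to $\im\tau=X/2$ and use $|\eta|\le1+|\tau|$. This bounds the integral by a
polynomial times $\exp(-\frac{X^2}4+\frac{Y^2}4+\frac{|XY|}2+|Y|)$.

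Let $\vartheta(Y)$ be smooth and real, vanish for $Y\le-1$, and satisfy
$\vartheta(Y)+\vartheta(-Y)=1$. The function $k=(\Delta-1)(\vartheta K_0)$ is supported in
$|Y|\le1$ and is in the Schwartz class. By symmetry, $\hat k$ is real. Two integrations by
parts in $Y$ give $\hat k=B_0+\zeta B_1$ on $S^1$. So $b-\hat k=(|\xi|^2-1)b_1$ for a real
Schwartz function $b_1$. We take $K=\vartheta K_0+\check b_1$. Then
$M=\frac i2B_1+\frac1{2\pi}\int b_1\,d\zeta$.
\end{proof}

Let $e_n$ be the arc of $\p\Omega_n$ with the same parameter interval as $e$. It is a graph over
the $X$-axis, with slope at most $\delta_n\to0$. We view $f1_{e_n}$ as a function $f_e$ of $X$,
and we let $\nu_e$ be its semiclassical measure on $e\times\RR$. Let $d(x)$ be the distance from
$x\in e_n$ to the endpoints of $e_n$. A real function $\chi\in C_c^\infty(\RR^2)$ is
\emph{admissible} if, for every $A>0$,
\begin{equation}\label{eq:nofocus}
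\int_{\{d\le Ah\}}|\chi f|^2d\sigma\to0 .
\end{equation}
This is clearly the case when $\chi$ vanishes near the vertices.

\begin{lem}\label{lem:edge}
If $b$ is adapted to $e$ and $\chi$ is admissible, then
\[
\im\int_{e_n}\chi\;b(hD)u\;\bar f\,d\sigma\to\frac12\int\chi B_1\,d\nu_e .
\]
\end{lem}

\begin{proof}
For a fixed small $c'$ and $x\in e_n$, the disc of centre $x$ and radius $2c'd(x)$ meets
$\p\Omega_n$ only along $e_n$. If $x'\in\overline{\Omega_n}$ is in this disc, then $x-x'$ lies in
$\{Y\le\delta_n|X|\}$, where $K$ decays. Let $\chi_0$ be a cutoff function supported in the disc
of radius $2$ and equal to $1$ on the unit disc. We test \eqref{eq:ext} against $h^{-2}K_x$, where
\[
K_x(x')=\chi_0\Big(\frac{x-x'}{c'd(x)}\Big)K\Big(\frac{x-x'}h\Big).
\]
For $d(x)\ge h$ we obtain
\[
b(hD)u(x)=h^{-1}\int_{e_n}K_xf\,d\sigma+h^{-2}\int K_x\,g+O\big(h^{1/2}/d(x)\big).
\]
The remainder is the integral of $u$ against a rapidly decaying kernel on $|x-x'|\ge c'd(x)$. It
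is bounded by using \eqref{eq:disc} on dyadic annuli.

We now work in $L^2(e_n\cap\{d\ge Ah\})$. The remainder is $O(A^{-1/2})$. By Schur's test, the
second term is $O(h^{-1/2}\|g\|)$, and the first one differs from $M(hD)f_e$ by
$O(\delta_n+A^{-1})$. On $\{d\le Ah\}$, both $b(hD)u$ and $M(hD)f_e$ are bounded in $L^2$ for
fixed $A$, since $|b(hD)u|\le Ch^{-1/2}$ by \eqref{eq:disc}. By \eqref{eq:nofocus}, this region
does not contribute. Letting $n\to\infty$ and then $A\to\infty$, we see that the integral converges
to $\int\chi M\,d\nu_e$.
\end{proof}

\begin{lem}\label{lem:product}
Let $\chi$ be admissible and let $\beta$ be a real trigonometric polynomial on $S^1$. Then
\eqref{eq:reflection} holds for $a=\chi\beta$, with $\nu_e$ restricted to $|\tau|\le1$.
\end{lem}

\begin{proof}
By a partition of unity, we may assume that the support of $\chi$ meets at most two edges, and that
they are adjacent. Let $b$ be adapted to both. The symbolic calculus gives
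\[
h^{-1}\im\big\langle(h^2\Delta-1)u,\chi\,b(hD)u\big\rangle\to\int b\;\xi\cdot\nabla\chi\,d\mu .
\]
By \eqref{eq:ext} and Lemma \ref{lem:edge},
\begin{equation}\label{eq:adapted}
\int b\;\xi\cdot\nabla\chi\,d\mu=-\frac12\sum_e\int\chi B_1\,d\nu_e .
\end{equation}

For each of the two edges, write $\beta=p_0(\tau)+\zeta p_1(\tau)$ with polynomials $p_i$. Let
$\phi\in C_c^\infty(\RR)$ be equal to $1$ on $[-1,1]$. By Hermite expansion, $\phi p_i$ is a limit
in the Schwartz class of functions $G_i$ that are polynomials times $e^{-\tau^2}$. The four
directions $\pm\bt_e$ are distinct. Using fixed cutoff functions on the circle, we modify $\beta$
near them so that it equals $G_0+\zeta G_1$ near $\pm\bt_e$. Any real Schwartz extension $b$ of the
result is adapted to both edges, with $B_1=G_1$ for $|\tau|\ge1$. In the limit, $b\to\beta$ in
$C^1(S^1)$ and $B_1\to\phi p_1$ uniformly. We pass to the limit in \eqref{eq:adapted}, and then let
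$\phi$ decrease to $1_{[-1,1]}$.
\end{proof}

\begin{lem}\label{lem:nofocus}
Every real $\chi\in C_c^\infty(\RR^2)$ is admissible.
\end{lem}

\begin{proof}
By Lemma \ref{lem:product} and density in $C^1$, \eqref{eq:reflection} holds when $a$ vanishes near
the vertices. So $\xi\cdot\nabla_x\mu=0$ inside $Q$. Near an interior point of an edge, testing with
symmetric functions shows that the sum of $\mu$ and of its mirror image satisfies the same equation.
Thus $\mu$ is invariant along the billiard trajectories that avoid the vertices.

Fix a vertex $v$ and a small $r_0>0$. Let $\mathcal F$ be the set of points $(v+r\xi,\xi)$ in
$Q\times S^1$, with $r_0\le r\le2r_0$, whose forward trajectory meets no vertex. This condition
excludes only countably many $\xi$. The images of $\mathcal F$ at the times $3kr_0$, $k\ge0$, are
disjoint and have the same measure. So $\mu(\mathcal F)=0$.

Let $v_n\in\p\Omega_n$ correspond to $v$, and set $U_n(x)=h^{1/2}u(v_n+hx)$. By \eqref{eq:disc}, a
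subsequence converges weakly in $H^1_{\mathrm{loc}}$ to a solution $U$ of $(\Delta-1)U=0$ in the
wedge of $Q$ at $v$, with the Dirichlet condition. We show that $U=0$.

In polar coordinates $(r,\alpha)$, let $\phi=\Theta(\alpha)r^{-1/2}e^{ir}$, where $\Theta$ is smooth
and supported inside the wedge. For a radial function $\psi$ we have
\[
(\Delta-1)(\psi\phi)=-(2i\psi'+\psi'')\phi+O(|\psi|r^{-5/2}).
\]
Let $\psi_0$ be smooth, vanish for $r\le1$ and equal $1$ for $r\ge2$. Define
\[
S_A(U,\Theta)=A^{-1}\int U\,\psi_0'(r/A)\,\bar\phi\,dx .
\]
We test the equation of $U_n$ against $\psi\phi$, with $\psi=\psi_0(r/A)-\psi_0(hr/r_0)$. For large
$n$, this function is supported in the interior of the rescaled domain. Its norm is $O(h^{-1/2})$,
while the rescaled source has norm $o(h^{1/2})$. Using \eqref{eq:disc} on dyadic annuli, we get
\[
S_A(U_n,\Theta)=S_{r_0/h}(U_n,\Theta)+O(A^{-1})+o(1).
\]
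The first term on the right is the scalar product of $u$ with
$r_0^{-1}\psi_0'(r/r_0)\Theta\,r^{-1/2}e^{ir/h}$, in polar coordinates centred at $v_n$. The
semiclassical measure of this function is carried by $\mathcal F$, so it is singular with respect to
$\mu$. The scalar product thus tends to zero (see \cite{Ger}).

Hence $S_A(U,\Theta)\to0$ as $A\to\infty$. Since $|S_A(U,\Theta)|\le C\|\Theta\|_{L^2}$, this remains
true for the Dirichlet eigenfunctions $\Theta=\sin\lambda\alpha$ of the angular interval. The
corresponding coefficient of $U$ is a multiple of the Bessel function $J_\lambda(r)$, because
$U\in H^1_{\mathrm{loc}}$. The asymptotics of $J_\lambda$ force this multiple to vanish. So $U=0$.

It follows that $U_n\to0$ in $L^2_{\mathrm{loc}}$, and in $H^1_{\mathrm{loc}}$ by \eqref{eq:energy}.
We finally use \eqref{eq:rellich} with $X=\chi_0((x-v_n)/Ah)X_0$, where $\chi_0\ge0$ and the constant
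vector $X_0$ points strictly outwards on both edges at $v$. This gives \eqref{eq:nofocus}.
\end{proof}

Theorem \ref{thm:reflection} follows from Lemmas \ref{lem:product} and \ref{lem:nofocus}, because both
sides of \eqref{eq:reflection} are continuous for the $C^1$ norm.

\end{appendix}

\end{document}
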